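\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sM}{\mathsf M}

\title{Undecidability of linear trace inequalities for the adjacency
matrices of finite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm can decide, for a given integer polynomial $p$ in
one variable, whether $\tr p(A)\ge 0$ holds for the adjacency matrix $A$ of
every finite graph. Equivalently, linear inequalities between the numbers of
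closed walks of different lengths are undecidable. This remains so under the
promise that either the average of $p$ over the eigenvalues is at least $1$
for every graph, or it is at most $-1$ for some connected cubic graph. The
proof rests on a transfer theorem, which replaces an arbitrary local
inequality for colored cubic graphs, up to a prescribed error, by a single
trace inequality for all graphs. We apply it to the subgroup tests of Bowen,
Chapman, Lubotzky and Vidick. As consequences, the set of limiting eigenvalue
distributions of cubic graphs is not computable, linear inequalities between
their eigenvalue counts in intervals are undecidable, and there is no
computable bound on the order of a bounded degree graph that reproduces the
eigenvalue distribution of a given cubic graph to a given accuracy.
\end{abstract}

\section{Introduction}

The trace method is a basic tool of spectral graph theory. One applies a
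polynomial filter to the adjacency matrix, interprets the trace of the result
as a combination of walk counts, and draws a conclusion about the location of
the eigenvalues. It gives, e.g., the limiting spectrum of regular graphs of
large girth \cite{McKay} and constraints on the limiting spectra of arbitrary
regular graphs \cite{Serre}.

Let $G$ be a finite simple graph with $|G|=n$ vertices, and let
$\lambda_1,\dots,\lambda_n$ be the eigenvalues of its adjacency matrix $A_G$.
For a polynomial $p(x)=\sum_j c_jx^j$, write
\begin{equation}\label{eq:trace}
 p[G]=\tr p(A_G)=\sum_{i=1}^n p(\lambda_i)=\sum_j c_jw_j(G),
 \qquad \mu_G=\frac1n\sum_{i=1}^n\delta_{\lambda_i}.
\end{equation}
Here $w_0(G)=n$, and $w_j(G)=\tr A_G^j$ is the number of closed walks of
length $j$. For $j\ge3$ it is the number of homomorphisms from the $j$-cycle
to $G$.

We study the following problem: given $p\in\mathbb Z[x]$, decide whether
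$p[G]\ge0$ for all $G$. For graphs of bounded degree, the valid inequalities
describe the weak closure of the set of measures $\mu_G$, because this
closure is convex. Which measures and which supports occur for such graphs
has been investigated by Serre \cite{Serre}, Ab\'ert, Thom and Vir\'ag
\cite{ATV}, and Koll\'ar and Sarnak \cite{KS}; see also \cite{Bordenave}. To
our knowledge, it has remained open whether the valid inequalities, or the
limiting measures, admit an effective description.

Several richer problems are known to be undecidable. Ioannidis and
Ramakrishnan \cite{IR} treat inequalities between homomorphism numbers of
arbitrary, possibly disconnected, patterns. Hatami and Norine \cite{HN} treat
linear inequalities between homomorphism densities, and Blekherman, Raymond
and Wei \cite{BRW} treat polynomial inequalities for weighted graphs. These
reductions start from Hilbert's tenth problem and use products of
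homomorphism counts. Such products are not available in \eqref{eq:trace},
which is additive over connected components.

For graphs of bounded degree, Cs\'oka \cite{Csoka} proves that it is
undecidable whether a limit of finite graphs can have all its neighborhoods
in a prescribed list. Bowen, Chapman, Lubotzky and Vidick \cite{BCLV} and
Bowen, Chapman and Vidick \cite{BCV} refute the Aldous--Lyons conjecture by
showing that the optimal value of a certain local test on finite group
actions cannot be approximated algorithmically. Lyons, Terlov and
Vidny\'anszky \cite{LTV} deduce that there is no computable bound on the
order of a graph that approximates given neighborhood statistics. These are
the results closest to ours. All of them use the full isomorphism types of
neighborhoods.

The spectrum carries much less information than neighborhood statistics, and
this causes three difficulties. (i) A trace sees no labels, and it adds up
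all closed walks of the same length. (ii) It is not enough to encode labeled
graphs by gadgets: the inequality must also hold for the graphs that are not
built from the gadgets, and these may imitate the gadgets spectrally. (iii)
The competing graphs need not be regular or even of bounded degree.

In this paper we show that the problem is undecidable. We encode the label of
an edge by the length of a string of diamonds. An exact trace formula for the
resulting cubic graphs allows us to design polynomial filters whose traces
count closed walks with prescribed labels. Further filters have nonnegative
traces that bound the distance of an arbitrary graph from an encoded one.
Together they transfer every local inequality to the spectrum
(Theorem~\ref{thm:transfer}). The undecidability theorem
(Theorem~\ref{thm:main}) follows from this and \cite{BCLV,BCV}. It implies
that the conclusion of \cite{LTV} holds even if only the eigenvalue
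distribution is to be approximated (Theorem~\ref{thm:conseq}). By contrast,
the eigenvalue distribution of a given regular graph can be estimated with a
number of queries that depends only on the accuracy \cite{CKSV}.

Section~\ref{sec:pre} fixes the notation and presents a general penalty
method. Section~\ref{sec:con} constructs the polynomial and proves the
transfer theorem. Section~\ref{sec:und} establishes the undecidability
results, and Section~\ref{sec:end} concludes.

\section{Preliminaries and a general penalty method}\label{sec:pre}

\subsection{Preliminaries}

All graphs are finite and simple. Multigraphs are finite and may have loops
and parallel edges; a loop contributes two to the degree. Cubic means
$3$-regular. The empty graph may occur in intermediate steps, and all
functionals vanish on it. Constants denoted by $C$, or hidden in $O(\cdot)$,
are computable from the data of the statement at hand and never depend on the
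graph.

Every edge, including a loop, has two opposite orientations $d$ and $\bar d$.
A \emph{closed walk} $\omega$ of length $m\ge1$ is a sequence
$(d_1,\dots,d_m)$ of oriented edges such that $d_j$ ends where $d_{j+1}$
begins, with indices modulo $m$. A \emph{reversal} is an index $j$ with
$d_{j+1}=\bar d_j$, and $i(\omega)$ is the number of reversals. The
\emph{support} of $\omega$ is the subgraph formed by its edges.

Suppose that the edges of a cubic multigraph $H$ carry labels from a finite
set $\cL$. The \emph{content} of a walk is the multiset of its labels,
written additively. Let $N(\alpha,i)$ be the number of closed walks in $H$
with content $\alpha$ and $i$ reversals, and put
$N(\alpha)=\sum_iN(\alpha,i)$. A \emph{walk functional} is a finite rational
linear combination of the $N(\alpha,i)$.

For $r\ge1$, the \emph{$r$-ball} at a vertex $v$ is the subgraph formed by
the edges that have an end at distance less than $r$ from $v$. Suppose that
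the vertices of $H$ are colored, not necessarily properly, from a fixed
finite set. An \emph{$r$-local function} $f(H,v)\in\Q$ depends only on the
isomorphism type of the rooted colored $r$-ball at $v$, and it is given by a
finite table. We write $f[H]=\sum_v f(H,v)$.

A \emph{subgroup test} $\mathsf T=(\Sigma,K,g)$ consists of a finite set
$\Sigma$, a finite subset $K$ of the free group on $\Sigma$, and a function
$g:2^K\to[0,1]\cap\Q$. The value of an action of this free group on a finite
nonempty set $\Omega$ is
\[
 \frac1{|\Omega|}\sum_{v\in\Omega}g\bigl(\{w\in K: w\text{ fixes }v\}\bigr),
\]
and $\val(\mathsf T)$ is the supremum of the values of all such actions. This
is the sofic value of \cite{BCLV}, with the challenges averaged into one
function $g$. We use the following result as a black box; see
\cite[Section 7]{BCLV}, whose Theorem 7.4 is proved in \cite{BCV}.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:bclv}
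From a Turing machine $\sM$ one can compute a subgroup test $\mathsf T$ and a
rational $\eta\in(0,1)$ such that $\val(\mathsf T)=1$ if $\sM$ halts, and
$\val(\mathsf T)\le1-\eta$ if $\sM$ does not halt.
\end{theorem}

\subsection{A general penalty method}

An \emph{edit} inserts or deletes one edge or one isolated vertex. We say
that $p$ is \emph{nonnegative on} a class $\cG$ if $p[G]\ge0$ for all
$G\in\cG$. The next lemma enlarges the class on which an inequality is valid.

\begin{lemma}\label{lem:penalty}
Let $p,e\in\Q[x]$, let $\cG$ be a class of graphs, and let $\cG'$ be a class
of cubic graphs. Suppose that every $G\in\cG$ can be turned into a member of
$\cG'$ by at most $e[G]$ edits. Suppose also that $p$ is bounded below on
$\mathbb R$, or that $\cG$ consists of cubic graphs. Then one can compute
$C>0$ from $p$ such that $p+Ce$ is nonnegative on $\cG$ whenever $p$ is
nonnegative on $\cG'$.
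\end{lemma}

\begin{proof}
Let $\tilde p=p$ on $[-3,3]$. Outside this interval, let $\tilde p$ be a
constant: a lower bound for $p$ in the first case, and $0$ in the second.
Compute a bound $V$ for $|p(0)|$ and the total variation of $\tilde p$. An
edge edit is a perturbation of rank two, so it changes the number of
eigenvalues in any half-line by at most two. Hence every edit changes
$\sum_i\tilde p(\lambda_i)$ by at most $2V$. If $G'\in\cG'$ is the edited
graph, then
$p[G]\ge\sum_i\tilde p(\lambda_i(G))\ge p[G']-2Ve[G]$.
\end{proof}

Our penalties $e$ will vanish on the graphs that encode labeled graphs.
Therefore the size of $C$ does not matter. The construction proceeds as
follows.

\medskip
\noindent\textbf{Algorithm 1} (from a local function to a polynomial).
\begin{enumerate}
\item Replace the local function $f$ by a walk functional $F$
(Theorem~\ref{thm:walks}).
\item Encode labels by lengths of strings of diamonds, and express $F$
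through traces on graphs with long strings (Lemmas~\ref{lem:formula} and
\ref{lem:read}).
\item Add penalties that extend the inequality to all cubic graphs
(Lemmas~\ref{lem:blocks} and \ref{lem:long}, Theorem~\ref{thm:cubic}).
\item Substitute a quadratic polynomial and add a last penalty that extends
it to all graphs (Lemma~\ref{lem:all}).
\end{enumerate}

\section{A detailed construction and its ingredients}\label{sec:con}

\subsection{From local functions to walk functionals}

\begin{theorem}\label{thm:walks}
From an $r$-local function $f$ one can compute a finite label set $\cL$ and a
walk functional $F$ with the following properties.
\begin{enumerate}
\item[(i)] Every labeled cubic multigraph $H$ has a vertex coloring such that
$F(H)\ge f[H]$.
\item[(ii)] Every colored bipartite cubic graph $H$ has a labeling such that
$F(H)=f[H]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $R=3\cdot2^r$, which exceeds the number of edges of an $r$-ball. A
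\emph{mark} is a triple consisting of a color, a side in $\{0,1\}$, and a
name in $\{1,\dots,3\cdot2^R\}$. Let $\cK$ be the complete bipartite graph
that joins the marks of side $0$ to those of side $1$, and let $\cL$ be its
edge set. We identify a subgraph $S$ of $\cK$ with the content in which each
edge of $S$ occurs once, and we write $|S|$ for its number of edges. For
connected $S$, let $c(S)$ be the number of closed walks in $S$ that use each
edge exactly twice. By Euler's theorem, $c(S)>0$.

Call a closed walk in $H$ \emph{bad} in each of the following cases.
\begin{enumerate}
\item[(b1)] It has length at most two and no reversal.
\item[(b2)] It has exactly two reversals and content $2a+2b$, where the
labels $a,b$ are equal or disjoint.
\item[(b3)] It has exactly two reversals and content $2a+2b+2c$, where the
labels $a,b,c$, not necessarily distinct, have a mark in common.
\item[(b4)] It has content $2S$, where $S$ is a cycle of $\cK$ with
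$|S|\le R$, but it is not a walk that uses twice each edge of a cycle of $H$
with content $S$.
\end{enumerate}
The number $\Pi$ of bad walks is a walk functional. This is clear for
(b1)--(b3). For (b4), a closed walk with content $S$ repeats no edge, so in a
cubic multigraph it is a cycle. Hence the number of walks of type (b4)
belonging to $S$ is $N(2S)-c(S)N(S,0)/(2|S|)$.

Let $\mathcal P$ be the set of pairs $(S,o)$, where $S$ is a connected
subgraph of $\cK$ of maximum degree at most three, every vertex of $S$ at
distance less than $r$ from the mark $o$ has degree three, and every edge of
$S$ has such an end. The marks color $S$, so $f(S,o)$ is defined. Put
\[
 F_0=\sum_{(S,o)\in\mathcal P}f(S,o)\,\frac{N(2S)}{c(S)}.
\]

Consider any labeled $H$. Call a vertex \emph{free} if it lies on no bad
walk, and \emph{clean} if all vertices within distance $2R$ of it are free.
Only $O(\Pi)$ vertices are not clean. By (b1), a free vertex $v$ meets no
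loop and no pair of parallel edges. Walking along two of its edges and back,
we see from (b2) that its three labels are distinct and meet pairwise. Since
$\cK$ has no triangle, they have exactly one mark in common. Assign this mark
and its color to $v$, and color the vertices that are not free arbitrarily.

Two adjacent free vertices have different marks. Otherwise, we extend their
edge by one edge at each end, walk along these three edges and back, and
obtain a walk of type (b3). Thus the label of an edge between free vertices
is the pair of their marks.

Next, the marks along a path of length at most $R$ consisting of free
vertices are distinct. If not, take a shortest subpath whose ends have equal
marks. Its length is not one, by the previous paragraph. Its length is not
two, since the labels at the middle vertex are distinct. Hence its labels
form a cycle $S$ of $\cK$, and walking along the subpath and back gives a
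walk of type (b4), a contradiction. Applying this to shortest paths, we find
that the marks are distinct on every vertex set of diameter at most $R$ that
contains a clean vertex.

Let $(S,o)\in\mathcal P$. A closed walk with content $2S$ has diameter at
most $|S|\le R$. If it contains a clean vertex, the marks therefore map its
support isomorphically onto $S$. Such a copy of $S$ supports exactly $c(S)$
walks with content $2S$. By the degree condition in $\mathcal P$, the copy is
the $r$-ball at its vertex with mark $o$. Conversely, the marked $r$-ball at
a clean vertex is a copy of exactly one member of $\mathcal P$. Consequently,
the contribution to $F_0$ of the walks with only clean vertices equals the
sum of $f(H,v)$ over the vertices $v$ whose $r$-ball has only clean vertices.
There are $O(\Pi)$ remaining walks and vertices, so
\begin{equation}\label{eq:F0}
 |F_0(H)-f[H]|\le C\,\Pi(H).
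\end{equation}
Thus $F=F_0+C\Pi$ satisfies (i).

For (ii), choose names greedily so that distinct vertices at distance at most
$R$ have different names. Mark each vertex by its color, side and name, and
label each edge by the marks of its ends. The marks map the support of every
closed walk of length at most $2R$ isomorphically onto the graph formed by
its labels. There is no walk of type (b1), as $H$ is simple. A walk of type
(b2) would be supported on one edge and have four reversals. A walk of type
(b3) would be supported on a star and have at least three reversals. The
isomorphism excludes (b4). Hence $\Pi=0$. The marks recovered above are the
given ones, and \eqref{eq:F0} yields $F(H)=f[H]$.
\end{proof}

\subsection{Strings of diamonds and their trace formula}

A \emph{diamond} is $K_4$ with one edge removed. Its two vertices of degree
two are its \emph{tips}. In a cubic graph, two triangles with a common vertex
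have a common edge. Hence each component of the union of all triangles is a
triangle, a diamond, or a component $K_4$ of the graph.

Let $\cT$ be the class of cubic graphs that have no component $K_4$ and in
which every vertex lies in a triangle. We recall their structure; cf.\ Oum
\cite{Oum}. The vertex set of $Y\in\cT$ is partitioned into $n_T$ triangle
blocks and $n_D$ diamond blocks. Call the vertices of the triangle blocks and
the tips of the diamonds \emph{ports}. The edges outside the blocks form a
perfect matching of the ports. Contract the triangle blocks, and replace each
maximal string of diamonds between them by an edge. This gives a cubic
multigraph $H$, the \emph{frame} of $Y$, in which an edge $e$ stands for a
string of $k_e\ge0$ diamonds. The other components of $Y$ are
\emph{necklaces}, i.e., cyclic strings of diamonds. Counting vertices and
triangles gives
\begin{equation}\label{eq:nTnD}
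 n_T=w_0-w_3/3,\qquad n_D=(w_3-2w_0)/4.
\end{equation}
For a cubic graph $H$ and integers $k_e\ge1$, we denote by $Y(H,k)\in\cT$ the
graph with this frame and no necklaces. It has no $6$-cycle.

\begin{lemma}\label{lem:blocks}
There is $e_1\in\Q[x]$ such that every cubic graph $G$ can be turned into a
member of $\cT$ by at most $e_1[G]$ edits, and $e_1[Y(H,k)]=0$.
\end{lemma}

\begin{proof}
Let $t_j$ be the number of closed walks of length $j$ without reversals. For
cubic graphs, the Ihara--Bass formula \cite{Bass} gives $t_3=w_3$ and
$t_6=w_6-12w_4+93w_0$. Let $c_j$ be the number of $j$-cycles, and let
$\theta$ be the number of pairs of triangles with a common edge. A walk
counted by $t_6$ follows a $6$-cycle, or one triangle twice, or two triangles
with a common edge. Therefore $t_3=6c_3$, $t_6=12c_6+6c_3+12\theta$, and
\[
 E:=w_0+\tfrac16(t_6-4t_3)=|G|-3c_3+2\theta+2c_6.
\]
To $|G|-3c_3+2\theta$, a triangle block contributes $3-3=0$, a diamond
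contributes $4-6+2=0$, and a $K_4$ contributes $4-12+12=4$. So $E$ equals
$2c_6$ plus the number of vertices that lie in no triangle or in a $K_4$.
Delete these vertices. Join each port that loses its edge to a new triangle
whose other two vertices are joined to the tips of a new diamond. This takes
$O(E)$ edits and produces a member of $\cT$. A fixed multiple of $E$ is the
required $e_1[G]$.
\end{proof}

We now work with formal Laurent series in $x$, and $\ord$ denotes the order
in $x$. Put $\lambda=1/x$ and $u=\lambda^3-\lambda^2-5\lambda+1$. Let
$\zeta=2x^3+\cdots$ be the power series solution of
\begin{equation}\label{eq:zeta}
 \chi:=2\zeta^2-u\zeta+2=0,
\end{equation}
and define
\begin{equation}\label{eq:rhotau}
 \gamma=\lambda^2-\lambda-3-\lambda\zeta,\qquad
 \rho=-\frac{\zeta(1-\zeta)}{\gamma}=-2x^5+\cdots,\qquad
 \tau=\frac{1-\zeta^2}{\gamma}=x^2+\cdots.
\end{equation}
For a closed walk $\omega$ in the frame, let $k(\omega)$ be the sum of the
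$k_e$ along $\omega$, with multiplicity. For $Y\in\cT$, define
\begin{equation}\label{eq:Theta}
 \Theta_Y=\sum_{m\ge1}\frac1m\sum_{\omega\text{ of length }m}
 \zeta^{k(\omega)}\rho^{\,i(\omega)}\tau^{\,m-i(\omega)}
 -2\sum_{\text{necklaces}}\log(1-\zeta^{k}),
\end{equation}
where $k$ in the last sum is the number of diamonds of the necklace. The next
lemma is a discrete instance of the scattering approach of Kottos and
Smilansky \cite{Kottos}.

\begin{lemma}\label{lem:formula}
There are computable power series $a(x)$ and $b(x)$ such that, for all
$Y\in\cT$,
\[
 \Theta_Y=\sum_{j\ge1}\frac{w_j(Y)}{j}x^j-n_Ta(x)-n_Db(x).
\]
In particular, each coefficient of $\Theta_Y$ equals $p[Y]$ for a computable
$p\in\Q[x]$ independent of $Y$.
\end{lemma}

\begin{proof}
Eliminate the two middle vertices of every diamond by a Schur complement.
This gives
\[
 \det(\lambda I-A_Y)=(\lambda^2-1)^{n_D}\det(Q-X).
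\]
Here $X$ is the permutation matrix of the matching of the ports, and $Q$ is
block diagonal with blocks $(\lambda+1)I-J_3$ for triangles and
$\lambda I-\frac{2}{\lambda-1}J_2$ for diamonds, where $J_k$ is the all-ones
matrix. Put
\[
 h=\frac{1+\lambda\zeta}{\lambda+\zeta}=x+\cdots,\qquad
 s(z)=\frac{1-hz}{z-h},\qquad Z=s(Q).
\]
Since $X^2=I$, we have $(Q-X)(I+hX)=(Q-hI)(I-ZX)$. Moreover,
$\det(I+hX)=(1-h^2)^{(3n_T+2n_D)/2}$, and $\det(Q-hI)$ is a product over the
blocks. Therefore
\begin{equation}\label{eq:det}
 \det(I-xA_Y)=a_0^{n_T}\,b_0^{n_D}\det(I-ZX)
\end{equation}
with computable $a_0,b_0\in1+x\Q[[x]]$ independent of $Y$.

To find the blocks of $Z$, note that
\[
 s(\lambda+\delta)=-\frac{\delta(1+\lambda\zeta)+\zeta(\lambda^2-1)}
 {\lambda^2-1+\delta(\lambda+\zeta)}.
\]
A diamond block of $Q$ has the eigenvalue $\lambda$ on $(1,-1)^T$ and the
eigenvalue $\lambda-4/(\lambda-1)$ on $(1,1)^T$. The corresponding values of
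$s$ are $-\zeta$ and $(4-\zeta u)/(u-4\zeta)$, and the latter equals $\zeta$
by \eqref{eq:zeta}. So this block of $Z$ has diagonal entries $0$ and
off-diagonal entries $\zeta$.

A triangle block of $Q$ has the eigenvalue $\lambda-2$ on the constant
vectors and $\lambda+1$ on their orthogonal complement. With
$y_1=\lambda^2+\lambda-1$ and $y_2=\lambda^2-2\lambda-1$, we have
$s(\lambda+1)=-(1+\zeta y_1)/(y_1+\zeta)$ and
$s(\lambda-2)=(2-\zeta y_2)/(y_2-2\zeta)$. Expansion verifies the polynomial
identities
\begin{align*}
 (1+\zeta y_1)\gamma-(1-\zeta)(1+2\zeta)(y_1+\zeta)&=(\zeta-\lambda-1)\chi,\\
 (2-\zeta y_2)\gamma-(1-\zeta)(2+\zeta)(y_2-2\zeta)&=(\lambda-2-\zeta)\chi.
\end{align*}
Since $\chi=0$, they give $s(\lambda+1)=\rho-\tau$ and
$s(\lambda-2)=\rho+2\tau$. So this block of $Z$ has diagonal entries $\rho$
and off-diagonal entries $\tau$.

Finally, expand $-\log\det(I-ZX)=\sum_j\tr(ZX)^j/j$ over periodic
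trajectories. A trajectory that enters a string runs through it and acquires
the factor $\zeta^{k_e}$. At a triangle it either turns back, with the factor
$\rho$, or continues along one of the other two strings, with the factor
$\tau$. A necklace carries two primitive trajectories, each of weight
$\zeta^k$. Hence $-\log\det(I-ZX)=\Theta_Y$. Taking $-\log$ in
\eqref{eq:det} and using \eqref{eq:nTnD} completes the proof.
\end{proof}

Let $\cT_\ell$ be the class of graphs in $\cT$ in which every $k_e$ is at
least $\ell$ and every necklace has at least $\ell$ diamonds.

\begin{lemma}\label{lem:long}
For $\ell\ge2$ one can compute $e_2\in\Q[x]$ such that every $Y\in\cT$ can be
turned into a member of $\cT_\ell$ by at most $e_2[Y]$ edits, and
$e_2[Y(H,k)]=0$ whenever all $k_e\ge\ell$.
\end{lemma}

\begin{proof}
By \eqref{eq:rhotau}, the term of a walk $\omega$ of length $m$ in
\eqref{eq:Theta} has order $3k(\omega)+2m+3i(\omega)$, which we call the
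order of $\omega$. Call $\omega$ \emph{elementary} if it has no reversal or
has the form $(d,\bar d)$. In the second case, its order is $6k_e+10$, where
$e$ is its edge. The term of an elementary walk has leading coefficient at
least $1/m$.

Every other walk $\omega$ has length at least three and shares a vertex with
an elementary walk of smaller order. Indeed, if $i(\omega)\ge2$, then
$\omega$ reverses on some edge $e$ and has order at least $6k_e+12$. If
$i(\omega)=1$, repeated cancellation at the reversal leaves a nonempty closed
walk without reversals.

Let $\nu_j$ be the number of elementary walks of order $j$ plus the number of
necklaces with $3k=j$. These contribute at least $\nu_j/j$ to $[x^j]\Theta_Y$.
Every other contribution comes from a necklace with $3k<j$, or from a walk of
order at most $j$ that meets an elementary walk of order less than $j$. The
frame is cubic, so it follows that
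\[
 [x^j]\Theta_Y\ge\frac{\nu_j}{j}-C_j\sum_{i<j}\nu_i
\]
with computable $C_j$. Put $j_0=6\ell+9$, and define
$\beta_i=i\bigl(1+\sum_{i<j\le j_0}\beta_jC_j\bigr)$ for $i=j_0,\dots,1$.
Then
\[
 E:=\sum_{j=1}^{j_0}\beta_j[x^j]\Theta_Y\ge\sum_{j=1}^{j_0}\nu_j.
\]
The right side is at least the number of strings and necklaces with fewer
than $\ell$ diamonds. Inserting $\ell$ diamonds into each such string and
deleting each such necklace takes $O(\ell E)$ edits.

If $H$ is simple and all $k_e\ge\ell$, walks of length two have order at
least $6\ell+10$, and longer walks have order at least $9\ell+6$. Both
numbers exceed $j_0$, so $E=0$ on $Y(H,k)$. By Lemma~\ref{lem:formula}, a
suitable multiple of $E$ is the required $e_2[Y]$.
\end{proof}

\subsection{Determination of the labeled counts by traces}

We now read off labels from string lengths, in the spirit of the
reconstruction of metric graphs by Gutkin and Smilansky \cite{GS}. The error
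must be controlled on all of $\cT_\ell$, including the graphs whose strings
encode no label.

For $Y\in\cT_\ell$, call $j_e=k_e-\ell\ge0$ the \emph{weight} of an edge of
the frame, and let $j(\omega)$ be the sum of the weights along $\omega$. Put
\begin{equation}\label{eq:Xi}
 \Xi=n_D-\tfrac32\ell\,n_T=\sum_ej_e+\sum_{\text{necklaces}}k.
\end{equation}
By \eqref{eq:nTnD}, $\Xi$ is the trace of a polynomial in $A_Y$. Define the
polynomials
\begin{equation}\label{eq:Pm}
 b_{m,i}=(1-\zeta)^m(-\zeta)^i(1+\zeta)^{m-i},\qquad
 P_m=\sum_{\omega\text{ of length }m}\zeta^{j(\omega)}b_{m,i(\omega)}.
\end{equation}
The $P_m$ depend only on the weighted frame. By \eqref{eq:rhotau} and
\eqref{eq:Theta},
\begin{equation}\label{eq:windows}
 \Theta_Y=\sum_{m\ge1}\frac1m\gamma^{-m}\zeta^{m\ell}P_m
 -2\sum_{\text{necklaces}}\log(1-\zeta^k).
\end{equation}

\begin{lemma}\label{lem:read}
Given $m\ge1$ and $t\ge0$, one can compute $C$ and $\ell_0$ with the
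following property. For each $\ell\ge\ell_0$, one can compute
$q_{m,t}\in\Q[x]$ such that
\[
 \bigl|q_{m,t}[Y]-[\zeta^t]P_m\bigr|\le C\,\Xi/\ell
 \qquad\text{for all }Y\in\cT_\ell.
\]
The constant $C$ is independent of $\ell$.
\end{lemma}

\begin{proof}
We have $\ord\zeta=3$, and the orders of $1,\lambda,\lambda^2$ are distinct
modulo three. Hence every $\Psi\in\Q((x))$ has a unique and computable
expansion
\[
 \Psi=\psi_0+\psi_1\lambda+\psi_2\lambda^2,\qquad \psi_i\in\Q((\zeta)).
\]
Put $\varphi(\Psi)=\psi_0$. This map is $\Q((\zeta))$-linear, and
$\ord\varphi(\Psi)\ge\ord\Psi$. By \eqref{eq:zeta},
$\lambda^3=\lambda^2+5\lambda-1+2\zeta+2\zeta^{-1}$. Therefore
$\varphi(\gamma^j)$ is a Laurent \emph{polynomial} in $\zeta$ for every
$j\ge0$. The number
\[
 m\,[\zeta^{m\ell+t}]\,\varphi(\gamma^m\Theta_Y)
\]
is a fixed rational combination of finitely many coefficients of $\Theta_Y$.
By Lemma~\ref{lem:formula}, it equals $q_{m,t}[Y]$ for a computable
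$q_{m,t}$.

Insert \eqref{eq:windows}. The term with index $m$ contributes exactly
$[\zeta^t]P_m$. After multiplication by $\gamma^m$, the terms with indices
$m'>m$ have order at least $3(m+1)\ell$, so they contribute nothing if
$\ell>t$.

A walk $\omega$ of length $m'<m$ contributes a coefficient of
$\zeta^{m'\ell+j(\omega)}$ times one of finitely many fixed Laurent
polynomials. This contribution is bounded independently of $\ell$ and of the
weights. For $\ell\ge\ell_0$, it vanishes unless $j(\omega)\ge\ell/2$. In
that case $\omega$ contains an edge of weight at least $\ell/(2m)$. By
\eqref{eq:Xi} there are at most $2m\Xi/\ell$ such edges, and each of them
lies on $O(1)$ walks of length less than $m$.

Finally, there are at most $\Xi/\ell$ necklaces. Each contributes $O(1)$,
since $\varphi(\gamma^m)$ is a fixed Laurent polynomial and the coefficients
of $\log(1-\zeta^k)$ in $\zeta$ have absolute value at most one.
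\end{proof}

\begin{theorem}\label{thm:cubic}
From a walk functional $F$ with label set $\cL$ and a rational
$\varepsilon>0$, one can compute $p\in\Q[x]$ and positive integers $k_a$,
$a\in\cL$, with the following properties.
\begin{enumerate}
\item[(i)] If $F(H)\ge0$ for all labeled cubic multigraphs $H$, then $p$ is
nonnegative on all cubic graphs.
\item[(ii)] If $H$ is a labeled cubic graph and each edge with label $a$ is
given $k_a$ diamonds, then $p[Y(H,k)]\le F(H)+\varepsilon|H|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $m_0$ bound the lengths of the walks counted by $F$. Identify $\cL$ with
$\{0,\dots,|\cL|-1\}$, and represent the label $a$ by the weight
$J_a=(2m_0+1)(m_0+1)^a$. Call these weights \emph{legal}, and let $J$ be the
largest of them.

Suppose first that all weights of a frame $H$ are legal. For $m\le m_0$,
\[
 P_m=\sum_{|\alpha|=m}\zeta^{J(\alpha)}\sum_{i=0}^mN(\alpha,i)\,b_{m,i},
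\]
where $J(\alpha)$ is the total weight of the content $\alpha$. Distinct
contents of size $m$ have total weights that differ by at least $2m_0+1$. The
polynomial $b_{m,i}$ has degree $2m$ and lowest term $\pm\zeta^i$. Hence the
polynomials $\zeta^{J(\alpha)}b_{m,i}$ are linearly independent, and each
$N(\alpha,i)$ is a computable rational combination of the coefficients of
$P_m$. We thus obtain a finite combination
\[
 \widetilde F=\sum_{m\le m_0}\sum_t c_{m,t}\,[\zeta^t]P_m,
\]
defined for arbitrary weights, which equals $F(H)$ when all weights are
legal.

Each edge lies on $O(1)$ closed walks of length at most $m_0$. The
contribution of a single walk to $\widetilde F$ is bounded independently of
the weights. So changing one weight changes $\widetilde F$ by at most a
constant $C_1>0$ that depends only on $F$. Under the hypothesis of (i), it
follows that
\begin{equation}\label{eq:illegal}
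 \widetilde F\ge-C_1\cdot\#\{e: j_e\text{ is not legal}\}.
\end{equation}

We next bound the number of illegal weights. A closed walk of length two has
no reversal or two reversals, so \eqref{eq:Pm} gives
\[
 \frac{P_2}{(1-\zeta)^2}=2\sum_e\zeta^{2j_e+2}
 +(1+\zeta)^2\sum_{\substack{\omega\text{ of length }2\\ i(\omega)=0}}
 \zeta^{j(\omega)}.
\]
All coefficients on the right are nonnegative, and the last sum is empty if
$H$ is simple. Choose an integer $W\ge J$ with $3JC_1/W\le\varepsilon$, and
put
\[
 U=\sum_{\substack{0\le j\le W\\ j\text{ not legal}}}
 [\zeta^{2j+2}]\frac{P_2}{(1-\zeta)^2}.
\]
This is a finite combination of coefficients of $P_2$. It is at least the
number of edges with an illegal weight not exceeding $W$, and it vanishes on
simple frames with legal weights. At most $\Xi/W$ edges have weight greater
than $W$. Hence, under the hypothesis of (i), \eqref{eq:illegal} yields
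\begin{equation}\label{eq:FU}
 \widetilde F+C_1U+C_1\Xi/W\ge0\quad\text{on }\cT_\ell\text{ for every }\ell.
\end{equation}

The combination $\widetilde F+C_1U$ does not depend on $\ell$.
Lemma~\ref{lem:read} therefore provides a constant $C_2$ and, for each
sufficiently large $\ell$, a polynomial $q$ such that
$|q[Y]-\widetilde F-C_1U|\le C_2\Xi/\ell$ on $\cT_\ell$. Fix such an
$\ell\ge2$ with $6JC_2/\ell\le\varepsilon$. Put $k_a=\ell+J_a$, and define
$p_0\in\Q[x]$ so that, on $\cT$,
\[
 p_0[Y]=q[Y]+(C_1/W+C_2/\ell)\,\Xi.
\]
Under the hypothesis of (i), $p_0$ is nonnegative on $\cT_\ell$ by
\eqref{eq:FU}. For the graph $Y(H,k)$ in (ii), we have $\widetilde F=F(H)$,
$U=0$ and $\Xi\le\frac32J|H|$. Thus
\[
 p_0[Y(H,k)]\le F(H)+\tfrac32J\,(C_1/W+2C_2/\ell)\,|H|
 \le F(H)+\varepsilon|H|.
\]

Now apply Lemma~\ref{lem:penalty} twice: first with $e_2$, to pass from
$\cT_\ell$ to $\cT$, and then with $e_1$, to pass from $\cT$ to all cubic
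graphs. The resulting polynomial $p=p_0+Ce_2+C'e_1$ satisfies (i). Both
penalties vanish on $Y(H,k)$, so it also satisfies (ii).
\end{proof}

\begin{remark}
The order of the choices is essential. The constant $C_1$ depends only on
$F$, the cutoff $W$ depends on $C_1$, the constant $C_2$ depends on $W$, and
$\ell$ is chosen last. This is why Lemma~\ref{lem:read} needs a constant that
is independent of $\ell$.
\end{remark}

\subsection{Removing the restriction on the degrees}

The \emph{truncation} $Y^\triangle$ of a cubic graph $Y$ is obtained by
replacing every vertex by a triangle. It is cubic, has $3|Y|$ vertices and
$|Y|$ triangles, and has no $4$-cycle. Its spectrum is well known
(cf.\ \cite{KS}):
\begin{equation}\label{eq:trunc}
 \det(zI-A_{Y^\triangle})=\bigl(z(z+2)\bigr)^{|Y|/2}
 \det\bigl((z^2-z-3)I-A_Y\bigr).
\end{equation}
To verify this, write $A_{Y^\triangle}=X+PP^T-I$, where $X$ exchanges the two
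halves of each edge of $Y$ and $P$ is the incidence matrix between half-edges
and vertices. Then use $X^2=I$, $P^TP=3I$, $P^TXP=A_Y$ and the matrix
determinant lemma.

\begin{lemma}\label{lem:all}
From $p\in\Q[x]$ and a rational $\varepsilon>0$, one can compute $q\in\Q[x]$
such that $q[Y^\triangle]\le p[Y]+\varepsilon|Y|$ for all cubic graphs $Y$,
and $q$ is nonnegative on all graphs whenever $p$ is nonnegative on all cubic
graphs.
\end{lemma}

\begin{proof}
By \eqref{eq:trunc}, the polynomial
$p_1(x)=\frac12p(x^2-x-3)-\frac1{12}\bigl(p(3)+p(-3)\bigr)$ satisfies
$p_1[Y^\triangle]=p[Y]$. Choose $k\ge1$ with $2k>\deg p_1$, and put
$p_2=p_1+\frac\varepsilon3(x/3)^{2k}$. Then $p_2$ is bounded below on
$\mathbb R$, and
\[
 p[Y]\le p_2[Y^\triangle]\le p[Y]+\varepsilon|Y|.
\]
By Lemma~\ref{lem:penalty}, it suffices to find a trace that vanishes on
truncations and bounds the number of edits needed to reach a truncation.

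Let $G$ be any graph, with degrees $d_v$ and with $c_j$ cycles of length $j$.
Since $w_2=\sum_v d_v$ and $w_4=2\sum_v d_v^2-\sum_v d_v+8c_4$, we have
\[
 E_0:=\tfrac12(w_4+w_2)-6w_2+9w_0=\sum_v(d_v-3)^2+4c_4.
\]
Put $E_1=w_0-w_3/2+19E_0$. It vanishes on truncations.

Call a triangle \emph{good} if its vertices have degree three and lie on no
$4$-cycle. Good triangles are vertex-disjoint, and two of them are joined by
at most one edge. Since $\binom d2\le6(d-3)^2$ for $d\ne3$, the number of
other triangles is at most
\[
 \sum_{v:\,d_v\ne3}\binom{d_v}2+12c_4\le6E_0.
\]
Hence the number $n'$ of vertices outside good triangles satisfies
$n'\le w_0-3c_3+18E_0=E_1-E_0$. The sum of their degrees is at most
$3n'+E_0\le3E_1$.

Delete these vertices and contract the good triangles. The result is a simple
graph of maximum degree at most three that lacks at most $3E_1$ half-edges.
For each missing half-edge, attach a new copy of $K_4$ with one edge
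subdivided, using the subdividing vertex. We obtain a cubic graph whose
truncation differs from $G$ by $O(E_1)$ edits. A fixed multiple of $E_1$ is
the required penalty.
\end{proof}

We can now state the transfer theorem.

\begin{theorem}\label{thm:transfer}
From an $r$-local function $f$ and a rational $\varepsilon>0$, one can
compute $p\in\Q[x]$ and a positive integer $L$ with the following properties.
\begin{enumerate}
\item[(i)] If $f[H]\ge0$ for all colored cubic multigraphs $H$, then
$\tr p(A_G)\ge0$ for all graphs $G$.
\item[(ii)] For every connected colored bipartite cubic graph $H$, there is a
connected cubic graph $Y$ with $|Y|\le L|H|$ and
$\tr p(A_Y)\le f[H]+\varepsilon|H|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:walks} to $f$, and apply Theorem~\ref{thm:cubic} to
the resulting $F$ with the accuracy $\varepsilon/2$. Put
$L=9+18\max_ak_a$, so that $|Y(H,k)^\triangle|\le L|H|$. Then apply
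Lemma~\ref{lem:all} with the accuracy $\varepsilon/(2L)$. Assertion (i)
follows by combining the three implications. For (ii), use the labeling from
Theorem~\ref{thm:walks}(ii) and take $Y=Y(H,k)^\triangle$.
\end{proof}

\section{An undecidability analysis}\label{sec:und}

\begin{theorem}\label{thm:main}
From a Turing machine $\sM$ one can compute $p_\sM\in\mathbb Z[x]$ with the
following properties.
\begin{enumerate}
\item[(i)] If $\sM$ does not halt, then $\tr p_\sM(A_G)\ge|G|$ for every
graph $G$.
\item[(ii)] If $\sM$ halts, then $\tr p_\sM(A_Y)\le-|Y|$ for some nonempty
connected cubic graph $Y$.
\end{enumerate}
Consequently, for every class $\cG$ of graphs that contains the connected
cubic graphs, it is undecidable whether a given integer polynomial is
nonnegative on $\cG$.
\end{theorem}

\begin{proof}
Take $\mathsf T=(\Sigma,K,g)$ and $\eta$ from Theorem~\ref{thm:bclv}. Let $B$
be a prism $C_{2k}\square K_2$ with $k\ge2$ and $2k+1\ge|\Sigma|$. It is a
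connected bipartite cubic graph of cycle rank $2k+1$. Adding unused
generators does not change $\val(\mathsf T)$. We may therefore identify
$\Sigma$ with a free basis of the fundamental group of $B$ at a vertex $o$.
Represent each generator by a closed walk at $o$, and each $w\in K$ by the
corresponding concatenation of these walks and their reverses. Let $r\ge1$
exceed the lengths of all the concatenations.

Use the vertices of $B$ as colors. Call a vertex of a colored cubic
multigraph $H$ \emph{regular} if its three half-edges lead to vertices whose
colors are the three neighbors in $B$ of its own color. Call a vertex $v$ of
color $o$ \emph{sound} if all vertices at distance less than $r$ from $v$ are
regular. At a sound vertex, the walk of each $w\in K$ has a unique lift. Let
$K_v$ be the set of $w\in K$ whose lift is closed. Define the $r$-local
function
\[
 f(H,v)=\begin{cases}
 1-\eta-g(K_v),& v\text{ has color }o\text{ and is sound},\\
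 1-\eta,& v\text{ has color }o\text{ and is not sound},\\
 0,&\text{otherwise}.
 \end{cases}
\]

Suppose that $\sM$ does not halt, and let $\Omega$ be the set of vertices of
color $o$ in $H$. Each generator defines a partial map on $\Omega$: lift its
walk, provided that all vertices of the lift are regular, and take the end of
the lift. This map is injective because the reversed walk lifts uniquely.
Extend these maps to permutations of $\Omega$. In the resulting action, the
elements of $K$ that fix a sound vertex $v$ are exactly those in $K_v$. Since
$g\ge0$,
\[
 \sum_{v\text{ sound}}g(K_v)\le\val(\mathsf T)\,|\Omega|\le(1-\eta)|\Omega|.
\]
Thus $f[H]\ge0$ for every colored cubic multigraph $H$.

Suppose that $\sM$ halts. Some finite action has value at least $1-\eta/2$.
Since the value is an average over the orbits, we may take the action to be
transitive. The associated covering graph $H$ of $B$ is connected, simple,
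bipartite and cubic. Color it by the covering map. Then
$f[H]\le-\eta|H|/(2|B|)$.

Apply Theorem~\ref{thm:transfer} with $\varepsilon=\eta/(4|B|)$. If $\sM$
does not halt, the resulting $p$ is nonnegative on all graphs. If $\sM$
halts, there is a connected cubic graph $Y$ with
$p[Y]\le-\varepsilon|H|\le-\varepsilon|Y|/L$. Let $p_\sM$ be a positive
integer multiple of $1+(2L/\varepsilon)p$ with integer coefficients. It
satisfies (i) and (ii).
\end{proof}

\begin{remark}
A violated inequality has a finite witness. Theorem~\ref{thm:main} therefore
shows that the set of integer polynomials that are nonnegative on all graphs
is $\Pi^0_1$-complete. In particular, no sound proof system with
algorithmically checkable proofs establishes all valid inequalities of the
form \eqref{eq:trace}.
\end{remark}

We turn to eigenvalue distributions. Fix $\Delta\ge3$ and a class $\cG$ of
nonempty graphs of maximum degree at most $\Delta$ that contains the
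connected cubic graphs. Let $\mathcal M$ be the closure of
$\{\mu_G:G\in\cG\}$ in the Wasserstein distance $W_1$, which metrizes weak
convergence on $[-\Delta,\Delta]$. Let $s(\varepsilon)$ be the least $N$ such
that, for every connected cubic graph $Y$, some graph $G$ of maximum degree
at most $\Delta$ has $|G|\le N$ and $W_1(\mu_G,\mu_Y)\le\varepsilon$. By
compactness, $s(\varepsilon)$ is finite.

\begin{theorem}\label{thm:conseq}
The following statements hold.
\begin{enumerate}
\item[(i)] No algorithm, given a rational $\delta>0$ and a finitely supported
probability measure $\nu$ on $[-\Delta,\Delta]$ with rational atoms and
masses, computes the distance from $\nu$ to $\mathcal M$ with error at most
$\delta$.
\item[(ii)] No computable function of the positive integer $k$ bounds
$s(1/k)$ from above.
\item[(iii)] Given intervals $I_1,\dots,I_k$ with rational endpoints and
integers $c_1,\dots,c_k$, it is undecidable whether
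$\sum_jc_j\,\#\{i:\lambda_i(G)\in I_j\}\ge0$ holds for all $G\in\cG$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $\sM$, put $p=p_\sM$ and compute an integer Lipschitz constant
$\Lambda\ge1$ for $p$ on $[-\Delta,\Delta]$. We show that each of the three
procedures would decide whether $\sM$ halts.

For (i), put $\delta=1/(4\Lambda)$. Compute a finite $\delta$-net of the
probability measures on $[-\Delta,\Delta]$ that consists of rational
measures, and keep those whose reported distance to $\mathcal M$ is at most
$2\delta$. If $\sM$ does not halt, every kept measure $\nu$ satisfies
$\int p\,d\nu\ge1-3\Lambda\delta>0$. If $\sM$ halts, a net point within
$\delta$ of the measure $\mu_Y$ from Theorem~\ref{thm:main}(ii) is kept, and
it satisfies $\int p\,d\nu\le-1+\Lambda\delta<0$.

For (ii), Theorem~\ref{thm:main} shows that $\sM$ halts if and only if some
graph $G$ with at most $s(1/(2\Lambda))$ vertices has $p[G]<0$. Any
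computable upper bound for $s$ makes this a finite search.

For (iii), partition $[-\Delta,\Delta]$ into rational intervals $I_j$ of
length at most $1/(2\Lambda)$, and let $c_j$ be the value of $p$ at the
midpoint of $I_j$. The weighted eigenvalue count differs from $p[G]$ by at
most $|G|/2$. It is therefore nonnegative for all $G\in\cG$ if and only if
$\sM$ does not halt. Clearing denominators makes the $c_j$ integers.
\end{proof}

\begin{remark}
Neighborhood statistics determine the moments of $\mu_G$, and by Jackson's
theorem finitely many moments determine $\mu_G$ to a prescribed accuracy in
$W_1$, with explicit bounds. A computable bound for approximating
neighborhood statistics would thus give a computable bound for $s$. Hence
Theorem~\ref{thm:conseq}(ii) strengthens the theorem of \cite{LTV}. For
weighted matrices the situation is trivial, since every $\mu_Y$ is within
$\varepsilon$ of the eigenvalue distribution of a diagonal matrix of order
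$O(1/\varepsilon)$.
\end{remark}

\section{Conclusions}\label{sec:end}

We have shown that it is undecidable whether the trace of a given polynomial
in the adjacency matrix is nonnegative for all finite graphs. The result
holds with a gap proportional to the number of vertices, and the
counterexamples can be taken connected and cubic. It follows that the
limiting eigenvalue distributions of cubic graphs, and those of graphs with
any degree bound $\Delta\ge3$, have no effective description.

The main tool is a transfer theorem that turns an arbitrary local inequality
for colored cubic multigraphs into one trace inequality. It is independent of
the results on subgroup tests, which enter only in
Section~\ref{sec:und}.

Two questions are not addressed by the argument. The degree of $p_\sM$ grows
with $\sM$, so we do not know whether the problem is already undecidable for
polynomials of some fixed degree. Also, the encoding graphs are cubic, and we
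have not treated the class of $d$-regular graphs for a fixed $d\ge4$.

\end{document}
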